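# Hierarchical Correlation Clustering and Tree Fitting in a Constant Number of Parallel Rounds

Claude

*Autonomous unpublished manuscript*

## Abstract

Correlation clustering can be approximated within a constant factor in a constant number of massively parallel (MPC) rounds. We show that the same holds for an entire hierarchy of clusterings, however many layers it has. More generally, for every fixed $p\ge 1$ we fit a dissimilarity matrix by an ultrametric or a tree metric within a constant factor of the least possible $\ell_p$ error. The algorithm runs in $O(1)$ rounds, with strongly sublinear memory per machine and near-linear total memory. It returns the tree through parent pointers. Listing the fitted distances takes $O(\log\log n)$ further rounds, and we prove that this is necessary under the 1-vs-2 cycle conjecture.

## 1 Introduction

In correlation clustering [BBC04], every pair of objects is marked similar or dissimilar, and one seeks a partition that contradicts few marks. Cohen-Addad, Lattanzi, Mitrović, Norouzi-Fard, Parotsidis and Tarnawski [CLM+21] gave a constant-factor approximation in $O(1)$ rounds of sublinear-memory MPC. Later work lowered the parallel ratio to $3+\varepsilon$ [BCMT22] and then below $2$ [CLP+24]. Sequentially, the ratio is now just below $4/3$ [AK26].

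These algorithms cluster at a single resolution. When the data are distances, one usually wants all resolutions at once, that is, a tree. Fitting a tree to distances by least squares goes back to Cavalli-Sforza and Edwards [CE67]. Given a dissimilarity $D$ on $n$ points, the $\ell_p$ version asks for an ultrametric, or a tree metric, $U$ minimizing $\|D-U\|_p$.

For $p=\infty$, ultrametrics can be fitted exactly [FKW95] and trees within a factor $3$ [ABF+99]. For finite $p$, Ailon and Charikar [AC11] obtained the ratio $O((\log n\log\log n)^{1/p})$. Cohen-Addad, Das, Kipouridis, Parotsidis and Thorup [CDK+24] reached a constant for $p=1$. They did so through *hierarchical correlation clustering*: given edge sets $E_1,\dots,E_\ell$ with weights $w_i\ge0$, find partitions $Q_1,\dots,Q_\ell$, each refining the next, that minimize $\sum_i w_i\cdot\mathrm{disagreements}(Q_i,E_i)$. An, Kao, Lee and Lee [AKLL25] improved the constant for this problem to about $25.8$.

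Both constant-factor algorithms solve a linear program over all layers and then treat the layers one after another. This dependence looks hard to avoid, since a merge at the bottom binds every layer above it. *Can a whole hierarchy nevertheless be approximated in as few rounds as a single layer?* We show that it can.

**The MPC model.** The input is spread over machines with $O(n^\delta)$ words of memory each, for an arbitrary constant $\delta\in(0,1)$. In one round, each machine computes locally and exchanges at most $O(n^\delta)$ words. Input numbers fit in $O(1)$ words. The *1-vs-2 cycle conjecture* asserts that, for any such $\delta$ and polynomial total memory, one $n$-cycle cannot be distinguished from two $n/2$-cycles in $o(\log n)$ rounds.

**Our contribution.** We allow a sparse input: $D$ takes values in $[0,M]$, and only the $m$ pairs with $D<M$ are listed.

**Theorem 1.** *Fix $p\ge1$. There is an $O(1)$-round MPC algorithm with total memory $(m+n)\,\mathrm{polylog}\,n$ that outputs a rooted tree whose ultrametric $U$ satisfies, with probability at least $0.99$,*
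$$\|D-U\|_p\le O(p^4)\cdot\min_{U^*\text{ ultrametric}}\|D-U^*\|_p .$$
*The constant in the ratio is absolute.*

**Theorem 2.** *In $O(1)$ rounds, with total memory near-linear in $n$ plus the input size, and with probability at least $0.9$, one can compute*

1. *an $O(1)$-approximate hierarchical correlation clustering, for any number of layers and any weights;*
2. *an $O(p^4)$-approximate $\ell_p$ fit of an $n\times n$ dissimilarity matrix by a tree metric, for any fixed $p\ge1$.*

The case $\ell=1$ of the first item is the problem solved in [CLM+21]. We know of no earlier constant-factor algorithm for the general problems that runs in even polylogarithmically many rounds. The advance is in round complexity: our constants are large, and we have not tried to reduce them.

The trees above are given by parent pointers. Asking for the fitted distances themselves changes the complexity.

**Theorem 3.** *After $O(\log\log n)$ further rounds, each point can hold a label of $O(\log n)$ words such that $U(u,v)$ is determined by the labels of $u$ and $v$. Conversely, assume the 1-vs-2 cycle conjecture. Then no $o(\log\log n)$-round algorithm with polynomial total memory outputs, with probability $0.9$, all distances of a $\mathrm{polylog}\,n$-approximate $\ell_1$ ultrametric fit.*

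**Techniques and Roadmap.** We index candidate clusters by size instead of by layer, which leaves only $O(\log n)$ scales. At each scale we find almost-cliques, much as in [CLM+21, ACK19, AW22].

Candidates from different scales can contradict each other. In [CDK+24], a global linear program decides which candidates to drop, and the rest are assembled bottom-up. We keep that outline but remove the global step. Each point decides alone which of its $O(\log n)$ candidates to trust, and each candidate then picks a parent by a vote, all simultaneously.

The danger is that small errors accumulate along a chain of votes. We show that a point can be misplaced only if it lies in a cluster in which a constant fraction of the points have already paid for that very error. A maximal inequality then bounds the total error, with no dependence on the depth.

Section 2 fixes notation. Section 3 gives the algorithm, its analysis, its implementation and the proof of Theorem 2. Section 4 proves Theorem 3.

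## 2 Preliminaries

Let $V$ be the set of $n$ points, which we call vertices. The function $D$ is symmetric and has zero diagonal. Ultrametrics and tree metrics may assign distance zero to distinct vertices. Fix an optimal ultrametric $U^*\le M$, and let $\mathrm{OPT}=\|D-U^*\|_p$.

**Notation.** We view a distance threshold $t\in[0,M)$ as time, and write $\mathrm{time}[\cdot]$ for the measure of the set of times at which a statement holds. Put
$$N_t(u)=\{v:D(u,v)\le t\},\qquad O_t(u)=\{v:U^*(u,v)\le t\}.$$
The sets $O_t(u)$ are the *optimal clusters*. They form a laminar family. Let $r_j(u)$ be the $j$-th smallest entry in row $u$ of $D$, with $r_j(u)=M$ for $j>n$. Thus $|N_t(u)|\ge j$ exactly when $t\ge r_j(u)$. Define $r_j^*(u)$ from $U^*$ in the same way.

Set $\varepsilon=10^{-3}$, and let $\eta\ll\varepsilon$ be a small enough absolute constant. The symbol $\lesssim$ hides factors that depend only on $\eta$ and $\varepsilon$, and $C$ denotes such a factor.

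**Scales.** Draw $\theta\in[0,1)$ uniformly. The *scales* are the integers in $[2,n]$ of the form $\lceil(1+\eta)^{k+\theta}\rceil$ with $k\in\mathbb Z$. Let $j^+$ be the next integer of this form after $j$. A set *has scale $j$* if its size lies in $[j,j^+)$. Its size is then at most $(1+\eta)j$.

There are $O(\log n)$ scales, and every set of at least two vertices has one. A fixed integer $j\ge 2$ is a scale with probability at most $4/(\eta j)$.

For a nonnegative array $a$ indexed by vertices and scales, put
$$\|a\|=\Big(\sum_{u}\sum_j j\cdot a(u,j)^p\Big)^{1/p},\qquad a^\uparrow(u,i)=\sum_{j\ge i}a(u,j).$$
We use the same norm when the second index is an object $Y$ that carries a scale $j_Y$. The weight is then $j_Y$.

**Fact 2.1 (Hardy's inequality).** $\|a^\uparrow\|\lesssim p\|a\|$.

*Proof.* The $h$-th scale after $j$ is at least $(1+\eta)^hj/2$. Shifting $a$ by $h$ scales therefore gives an array of norm at most $(2(1+\eta)^{-h})^{1/p}\|a\|$. Sum over $h\ge0$. ∎

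**Fact 2.2 (averaging).** *Let $|\Omega|\le 3j$. If each time in a set $T$ belongs to at least $cj$ of the sets $T_w$, $w\in\Omega$, then $j|T|^p\le(3/c)^p\sum_{w\in\Omega}|T_w|^p$.*

*Proof.* We have $cj|T|\le\sum_w|T_w|$. Apply Hölder's inequality. ∎

Let $\mathcal L$ be a laminar family containing all singletons, and let $0<\mu<1$. The *$\mu$-closure* $\widehat B$ of $B\subseteq V$ is the union of all $K\in\mathcal L$ with $|K\cap B|\ge\mu|K|$. The maximal such sets $K$ are disjoint, so $|\widehat B|\le|B|/\mu$.

**Fact 2.3 (maximal inequality).** *For sets $B_t\subseteq V$,*
$$\sum_u\mathrm{time}[u\in\widehat B_t]^p\le(p/\mu)^p\sum_u\mathrm{time}[u\in B_t]^p .$$

*Proof.* This is the duality argument of Fefferman and Stein [FS71]. For weights $\omega\ge0$ on $V$, let $\omega^*(u)$ be the largest average of $\omega$ over a member of $\mathcal L$ containing $u$. Doob's inequality gives $\|\omega^*\|_q\le p\|\omega\|_q$, where $1/p+1/q=1$.

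If $|K\cap B_t|\ge\mu|K|$, then $\omega(K)\le\omega^*(K\cap B_t)/\mu$. Summing over the maximal such $K$ gives $\omega(\widehat B_t)\le\omega^*(B_t)/\mu$. Integrate over $t$, apply Hölder's inequality, and take the supremum over $\|\omega\|_q=1$. ∎

## 3 Algorithm

**Step 1: atoms.** For each scale $j$, form the graph $H_j$ in which $u$ and $v$ (possibly equal) are adjacent when
$$D(u,v)<\min\{r_{j^+}(u),\,r_{j^+}(v)\}.$$
Its neighborhoods $\Gamma_j(u)$ have size at most $(1+\eta)j$.

Make each vertex a *center* independently with probability $\min\{1,20\ln n/j\}$. A center $c$ is *dense* if $\Gamma_j(c)$ contains at least $(1-6\eta)j^2$ ordered adjacent pairs. Keep a dense center $c$ unless some dense center $c'$ with a smaller identifier has $|\Gamma_j(c)\cap\Gamma_j(c')|\ge j/2$. Each kept center $c$ yields an *atom*
$$X=\{u:|\Gamma_j(u)\cap\Gamma_j(c)|\ge0.6j\},\qquad j_X=j .$$
We call $j_X$ the scale of $X$, and regard atoms of different scales as different objects.

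An atom $X$ of scale $j$ is *alive* at time $t$ if at most $\varepsilon j$ of its members have $|N_t(u)|<j$, and at most $\varepsilon j$ have $|N_t(u)|\ge j^+$. These times form an interval, the *life* of $X$. Discard atoms that are never alive. Let
$$X_t=\{u\in X:|N_t(u)|\ge j_X\}$$
while $X$ is alive, and $X_t=\emptyset$ otherwise. An atom $X$ whose life has begun by time $t$ *points to* $Y$ at $t$ if $|X\cap Y_t|\ge\frac23j_X$.

**Step 2: trust.** A vertex $u$ *meets* $X$ at the first time that $u\in X_t$. It chooses a set $R(u)$ of *trusted* atoms among those it meets. Let $R_t(u)$ be the trusted atoms that it has met by time $t$. We say that $u$ is *charged for $Y$* at time $t$ in each of three cases:

- **(C1)** $u\in Y_t$ and $Y\notin R(u)$.
- **(C2)** $Y$ is alive and, for some $X\in R_t(u)$, exactly one of the statements "$X$ points to $Y$" and "$u\in Y_t$" holds.
- **(C3)** $Y\in R_t(u)$ and $Y$ points to no atom.

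Let $\mathrm{charge}(u,Y)$ be the total time for which $u$ is charged for $Y$. The vertex chooses $R(u)$ to minimize $\sum_Yj_Y\,\mathrm{charge}(u,Y)^p$. This choice does not depend on the choices of other vertices.

**Step 3: links.** Let $B_t(Y)$ be the set of vertices charged for $Y$ at time $t$. The atom $Y$ is *safe* at $t$ if it is alive and $|B_t(Y)|\le\varepsilon j_Y$. A vertex $u$ *supports* $Y$ at $t$ if $u\in Y_t$ and $Y\in R(u)$.

- A vertex *links* at the first time it supports a safe atom, and it links to that atom.
- An atom $X$ that is safe at some time links at the first time after its life at which at least $j_X/2$ of its members support one safe atom, and it links to that atom.

Ties are broken arbitrarily. Whatever remains unlinked links to a root at time $M$. The links and their times are the output.

Let $\mathrm{top}_t(u)$ be the object reached from $u$ by following links of time at most $t$. Define $U(u,v)$ as the first time at which $u$ and $v$ have the same top, and put
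$$Z_t(X)=\{u:\mathrm{top}_t(u)=X\}.$$
Links enter an atom only at its safe times and leave it only after its life. Times therefore increase along a path of links, and $U$ is an ultrametric.

### 3.1 Analysis

We first relate the atoms to the optimal clusters. We then show that the charges are small, and finally that the output errs only where vertices have been charged.

#### 3.1.1 Properties of the atoms

**Lemma 3.1.**

1. *Atoms of the same scale $j$ are disjoint, and have size between $(1-\varepsilon)j$ and $(1+\varepsilon)j$.*
2. *An atom points to itself throughout its life.*
3. *Suppose the life of $X$ has begun by time $t$, and $|X\cap Y_t|\ge j_X/2$ for some $Y\ne X$. Then $j_X<j_Y$, and the life of $X$ has ended.*

*Proof.* (1) Call $\Gamma_j(c)$ a dense set if $c$ is a dense center. By the degree bound, a dense set $S$ has size $(1\pm4\eta)j$, has at most $9\eta j^2$ outgoing edges, and contains at most $9\eta j^2$ ordered non-adjacent pairs.

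Let $S'$ be another dense set. Each pair in $(S\cap S')\times(S'\setminus S)$ is an edge leaving $S$ or a non-edge inside $S'$. Hence $|S\cap S'|\cdot|S'\setminus S|\le18\eta j^2$, so either $|S\cap S'|=O(\eta)j$ or $|S\triangle S'|=O(\eta)j$. Thus $|S\cap S'|\ge j/2$ is an equivalence relation, and we keep one center from each class.

The same edge counts show that the atom of $S$ differs from $S$ in $O(\eta)j$ vertices. A vertex in two atoms would have degree at least $1.2j-O(\eta)j$, which is impossible.

(2) While $X$ is alive, $|X_t|\ge(1-2\varepsilon)j_X$.

(3) By (1), $j_X\ne j_Y$. If $j_X>j_Y$, then all but $\varepsilon j_X$ members of $X$ have $|N_t(u)|\ge j_Y^+$, while at most $\varepsilon j_Y$ members of $Y$ do. This gives $|X\cap Y|\le2\varepsilon j_X$, a contradiction. So $j_X<j_Y$. At least $j_X/2$ members of $X$ then have $|N_t(u)|\ge j_Y\ge j_X^+$, so $X$ is no longer alive. ∎

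Let $O=O_t(u)$ have scale $j$. Call $u$ *regular* at $t$ if $N_t(u)$ also has scale $j$ and $|N_t(u)\triangle O|\le\eta j$. Call $O$ *clean* at $t$ if at most $\eta j$ of its vertices are not regular. The regular vertices of clean clusters are *good*.

There are at most $n^2$ distinct time intervals to consider, with at most $n$ clusters in each. So with probability $1-O(1/n)$, every clean cluster, at every time, has a regular vertex that is a center at its scale. We assume this from now on.

**Lemma 3.2.** *If $O$ has scale $j$ and is clean at $t$, there is a unique atom $Y$ of scale $j$ with $|Y\triangle O|\le\varepsilon j$. It is alive at $t$, and $Y_t$ contains every good vertex of $O$. Every member of $Y$ has at least $j/2$ neighbors in $O$ in the graph $H_j$.*

*Proof.* Regular vertices $u,v\in O$ with $D(u,v)\le t$ are adjacent in $H_j$. Each regular vertex is therefore adjacent to all but $2\eta j$ vertices of $O$, even if only regular neighbors are counted.

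A regular center is consequently dense, with at least $(1-2\eta)(1-4\eta)j^2$ adjacent pairs in its neighborhood. That neighborhood, the kept dense set $S$ equivalent to it, and the atom $Y$ of $S$ all differ from $O$ in $O(\eta)j$ vertices.

Every regular vertex has $(1-O(\eta))j$ neighbors in $S$, so it lies in $Y$. All but $O(\eta)j$ members of $Y$ are regular, so $Y$ is alive. Every member of $Y$ has $0.6j-O(\eta)j$ neighbors in $O$. Uniqueness follows from Lemma 3.1(1). ∎

In this situation we call $O$ the *target* of $Y$ at $t$ and write $O_t(Y)=O$. An atom has at most one target at a time. If it has none, we set $O_t(Y)=\emptyset$. Targets of different atoms of the same scale are disjoint, even at different times: otherwise they would be nested, and the two atoms would intersect.

Say that $u$ is *$j$-bad* at $t$ if it is not good and at least one of $N_t(u)$, $O_t(u)$ has scale $j$. Let $\mathrm{bad}(u,j)=\mathrm{time}[u\text{ is $j$-bad}]$.

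**Lemma 3.3.** *Over the choice of $\theta$, $\ \mathbb E\|\mathrm{bad}\|^p\le(C\cdot\mathrm{OPT})^p$.*

*Proof.* A vertex can be $j$-bad in three ways.

*Exactly one of the two sets has scale $j$.* This lasts at most $|r_j(u)-r^*_j(u)|+|r_{j^+}(u)-r^*_{j^+}(u)|$. The norm of the second term is at most that of the first. Sorting does not increase $\ell_p$ distances, so
$$\mathbb E\sum_{\text{scales }j}j\,|r_j(u)-r_j^*(u)|^p\le\frac4\eta\sum_{j=1}^n|r_j(u)-r_j^*(u)|^p\le\frac4\eta\sum_w|D(u,w)-U^*(u,w)|^p .$$

*Both have scale $j$, but they differ in more than $\eta j$ vertices.* Let $T$ be the set of such times. During $T$, both sets stay inside a fixed set $\Omega$ of size at most $3j$. Apply Fact 2.2 with $T_w=\{t\in T:w\in N_t(u)\triangle O_t(u)\}$. For fixed $u$ and $w$, the sets $T_w$ from different scales are disjoint subsets of an interval of length $|D(u,w)-U^*(u,w)|$. So this case has norm $\lesssim\mathrm{OPT}$.

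*The cluster $O_t(u)$ has scale $j$ and is not clean.* Let $\Omega$ be the largest optimal cluster of scale $j$ containing $u$. More than $\eta j$ vertices of $\Omega$ fall under one of the first two cases. Apply Fact 2.2 and sum over the at most $2j$ vertices $u\in\Omega$. The sets $\Omega$ of one scale are disjoint, so the norm of this case is at most $C$ times that of the first two. ∎

By Markov's inequality, $\|\mathrm{bad}\|\lesssim\mathrm{OPT}$ with probability at least $0.995$. We assume this too. The rest of the analysis is deterministic.

Let $W_t(Y)$ be the set $Y_t\cup O_t(Y)$ with the good vertices of $O_t(Y)$ removed. Let $\mathrm{wrong}(u,Y)=\mathrm{time}[u\in W_t(Y)]$.

**Lemma 3.4.** $\|\mathrm{wrong}\|\lesssim\mathrm{OPT}$.

*Proof.* Write $j=j_Y$. There are three cases.

*The atom $Y$ is alive and has no target.* At least $(1-3\varepsilon)j$ members $w$ have $N_t(w)$ of scale $j$. None of them is good, by Lemma 3.2 and the disjointness of atoms. By Fact 2.2, the set $T$ of such times satisfies $j|T|^p\le C^p\sum_{w\in Y}\mathrm{bad}(w,j)^p$. Only the at most $2j$ members of $Y$ are affected, so this case has norm $\lesssim\|\mathrm{bad}\|$.

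*There is a target, and $u\in W_t(Y)$ lies in it or has $N_t(u)$ of scale $j$.* Then $u$ is $j$-bad. For given $u$, $j$ and $t$, this can happen for at most two atoms $Y$. The norm is at most $2\|\mathrm{bad}\|$.

*There is a target, $u\in Y_t\setminus O_t(Y)$, and $|N_t(u)|\ge j^+$.* Then $\Gamma_j(u)\subseteq N_t(u)$. By Lemma 3.2, at least $j/2$ vertices $w\in\Gamma_j(u)\cap O_t(Y)$ satisfy $D(u,w)\le t<U^*(u,w)$. Apply Fact 2.2 with $\Omega=\Gamma_j(u)$, letting $T_w$ be the times at which $w$ is such a vertex. For fixed $u$ and $w$, the sets $T_w$ from different scales are disjoint, because $O_t(w)$ has scale $j$ during $T_w$. They lie in an interval of length $|D(u,w)-U^*(u,w)|$. This case has norm $\lesssim\mathrm{OPT}$. ∎

#### 3.1.2 Approximation Guarantee

**Lemma 3.5.** $\|\mathrm{charge}\|\lesssim p\cdot\mathrm{OPT}$.

*Proof.* Each vertex minimizes its own contribution to the norm, so it suffices to exhibit one choice of trusted sets. Let $u$ trust $X$ if, at some time, $u$ is a good vertex of the target of $X$. Denote such a target by $K(u,X)$. It is an optimal cluster of scale $j_X$ that contains $u$ and differs from $X$ in at most $\varepsilon j_X$ vertices.

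*Charges (C1) and (C2).* Let $Y$ be alive at $t$, and let $\widehat W$ be the $\frac14$-closure of $W=W_t(Y)$ with respect to the optimal clusters and singletons. We claim that no $u\notin\widehat W$ is charged for $Y$.

Suppose first that $u\in Y_t$. Since $u\notin W$, it is a good vertex of $O_t(Y)$. So it trusts $Y$, and $N_t(u)$ has scale $j_Y$. Any other $X\in R_t(u)$ therefore has a smaller scale, and laminarity gives $K=K(u,X)\subseteq O_t(Y)$. Now $K\setminus Y_t\subseteq W$, and $|K\cap W|<|K|/4$. Hence $|X\cap Y_t|\ge(\frac34-\varepsilon)j_X$, and $X$ points to $Y$. So $u$ is not charged.

Suppose next that $u\notin Y_t$. Since $u\notin W$, we have $u\notin O_t(Y)$. Assume that some $X\in R_t(u)$ points to $Y$. Then $X\neq Y$, since a vertex that has met $Y$ stays in $Y_t$ for the rest of the life of $Y$. By Lemma 3.1(3), $j_X<j_Y$. The cluster $K=K(u,X)$ is not contained in $O_t(Y)$ and is too small to contain a target of $Y$, so it is disjoint from $O_t(Y)$. Thus $K\cap Y_t\subseteq W$. This set has at least $(\frac23-\varepsilon)j_X\ge|K|/4$ vertices, contradicting $u\notin\widehat W$.

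This proves the claim. Applying Fact 2.3 to each $Y$, these charges have norm at most $4p\|\mathrm{wrong}\|$.

*Charges (C3).* Let $X$ be trusted by some vertex, and fix one target $K$ of $X$. Let $T$ be the set of times at which the life of $X$ has begun and $X$ points to no atom. Each $t\in T$ comes after that life, so $K$ lies inside one optimal cluster at time $t$, of scale $j\ge j_X$.

If more than three quarters of $K$ were good at $t$, then $X$ would point to the atom of that cluster. So at least a quarter of $K$ is $j$-bad. By Fact 2.2,
$$j_X|T|^p\le C^p\sum_{w\in K}\mathrm{bad}^\uparrow(w,j_X)^p .$$
At most $2j_X$ vertices receive this charge, and the sets $K$ of one scale are disjoint. So these charges have norm $\lesssim\|\mathrm{bad}^\uparrow\|\lesssim p\cdot\mathrm{OPT}$. ∎

The next lemma is the heart of the proof. It says that errors do not build up along paths of links.

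**Lemma 3.6.** *Let $Y$ be safe at $t$, and let $\widehat B$ be the $\frac1{10}$-closure of $B=B_t(Y)$ with respect to the clusters of $U$ and singletons. Then $Z_t(Y)\triangle Y_t\subseteq\widehat B$. In particular, $|Z_t(Y)\triangle Y|\le11\varepsilon j_Y$.*

*Proof.* The second claim follows from the first, because $|\widehat B|\le10\varepsilon j_Y$ and $|Y\setminus Y_t|\le\varepsilon j_Y$. All sets involved change only at values of $D$, so we may use induction on $t$.

Call $w$ a *witness* for an atom $X$ if $w\notin B$ and $X\in R_t(w)$. By (C2), a witness for $X$ lies in $Y_t$ exactly when $X$ points to $Y$. Here and below, pointing refers to time $t$.

Fix $u\notin\widehat B$. Let $X^1,\dots,X^r$ be the atoms it reaches through links of time less than $t$.

*Most members of each $X=X^i$ are witnesses for $X$.* The atom $X$ was safe at the time $s<t$ at which $u$ reached it. By induction, $Z=Z_s(X)$ differs from $X$ in at most $11\varepsilon j_X$ vertices. The set $Z$ is a cluster of $U$ containing $u$, so $|Z\cap B|<|Z|/10$. Moreover, all but $2\varepsilon j_X$ members of $X$ supported it at time $s$, by (C1) and safety. So the number of members of $X$ that are not witnesses for $X$ is at most
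$$\Big(\tfrac{1+12\varepsilon}{10}+11\varepsilon+2\varepsilon\Big)j_X<0.12\,j_X .$$

*Each link preserves the answer to "is it in $Y$?".* If $u$ links to an atom $X'$ by time $t$, then $u$ is a witness for $X'$. If $X^i$ links to $X'$ by time $t$, then $j_{X^i}/2$ members of $X^i$ supported $X'$. One of them is a witness for $X^i$, and hence also for $X'$. So $X^i$ points to $Y$ exactly when $X'$ does. It follows that, for every atom $X'$ reached from $u$ by time $t$,
$$u\in Y_t\iff X'\text{ points to }Y. \tag{1}$$

If $\mathrm{top}_t(u)$ is an atom that is alive at $t$, then by Lemma 3.1 it points to $Y$ exactly when it equals $Y$. So (1) gives $u\in Y_t\iff u\in Z_t(Y)$.

Otherwise $u\notin Z_t(Y)$, and we must exclude $u\in Y_t$. Suppose $u\in Y_t$.

- If $\mathrm{top}_t(u)=u$, then $u$ supports $Y$, by (C1). It would have linked by time $t$.
- If not, then $\mathrm{top}_t(u)=X^r$, whose life has ended and which points to $Y$ by (1). At least $(\frac23-0.12)j_{X^r}>j_{X^r}/2$ of its members lie in $Y_t\setminus B$, and they support $Y$. So $X^r$ would have linked by time $t$.

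Both cases are contradictions. ∎

Let $Z(X)$ be the set of vertices that ever reach $X$. If $X$ is ever safe, this is $Z_t(X)$ for the last safe times $t$, and otherwise it is empty. In both cases $|Z(X)|\le(1+12\varepsilon)j_X$. Define
$$\mathrm{off}(u,Y)=\mathrm{time}[Y\text{ is alive and }u\in Z_t(Y)\triangle Y_t].$$

**Lemma 3.7.** $\|\mathrm{off}\|\lesssim p^2\cdot\mathrm{OPT}$.

*Proof.* By Lemma 3.6 and Fact 2.3, the safe times contribute at most $10p\|\mathrm{charge}\|$.

When $Y$ is alive and unsafe, more than $\varepsilon j_Y/2$ charged vertices lie inside $Y$, or more than $\varepsilon j_Y/2$ lie outside it. For times of the first kind, use Fact 2.2 with $\Omega=Y$.

A vertex outside $Y$ is charged only when one of its trusted atoms points to $Y$. Since $Y_t$ only grows, this persists for the rest of the life of $Y$. So for times of the second kind we can use Fact 2.2 with a fixed set of $\lceil\varepsilon j_Y/2\rceil$ vertices, all charged at the first such time. Altogether,
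$$j_Y\cdot\mathrm{time}[Y\text{ is alive and unsafe}]^p\le C^p\sum_w\mathrm{charge}(w,Y)^p .$$
Only the at most $3j_Y$ vertices of $Y\cup Z(Y)$ are affected. So the unsafe times contribute $\lesssim\|\mathrm{charge}\|$. Now apply Lemma 3.5. ∎

Define $\mathrm{idle}(u,X)=\mathrm{time}[\mathrm{top}_t(u)=X\text{ and }X\text{ is not alive}]$.

**Lemma 3.8.** $\|\mathrm{idle}\|\lesssim p^3\cdot\mathrm{OPT}$.

*Proof.* Let $X$ be safe at some time. Let $T$ be the set of times after its life and before it links, and take $t\in T$.

If $X$ points to no atom, then at least $j_X/2$ of its members are charged for $X$ by (C3), namely those that supported it at a safe time.

Otherwise $X$ points to an atom $Y$ of larger scale. By Lemma 3.6, $Z_t(X)$ contains all but $11\varepsilon j_X$ members of $X$. So at least $j_X/2$ members of $X$ lie in $Y_t\setminus Z_t(Y)$.

Let $a(w,j)=\mathrm{off}(w,Y)$ for the atom $Y\ni w$ of scale $j$, and $a(w,j)=0$ if there is no such atom. Fact 2.2 gives
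$$j_X|T|^p\le C^p\sum_{w\in X}\big(\mathrm{charge}(w,X)+a^\uparrow(w,j_X)\big)^p .$$
Since $|Z(X)|\le2j_X$, we get $\|\mathrm{idle}\|\lesssim\|\mathrm{charge}\|+\|a^\uparrow\|\lesssim\|\mathrm{charge}\|+p\|\mathrm{off}\|$. ∎

**Theorem 3.9.** $\|D-U\|_p\lesssim p^4\cdot\mathrm{OPT}$.

*Proof.* Call $u$ *placed* at time $t$ if either

- $\mathrm{top}_t(u)=u$ and $O_t(u)=\{u\}$, or
- $\mathrm{top}_t(u)$ is an atom $Y$ and $u\in O_t(Y)$.

By Lemma 3.2, two placed vertices have the same top exactly when they lie in the same optimal cluster.

For an unplaced $u$, at least one of $O_t(u)$ and $\mathrm{top}_t(u)$ has a scale. Call the larger of these scales the *level* of $u$. At level $j$, the cluster of $u$ has size at most $2j$ in both $U$ and $U^*$. Let $\mathrm{lost}(u,j)$ be the time for which $u$ is unplaced at level $j$.

If $O_t(u)$ has scale $j$, then $u$ is $j$-bad or good. In the latter case $u\in Y_t\setminus Z_t(Y)$ for the atom $Y\ni u$ of scale $j$.

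Otherwise $X=\mathrm{top}_t(u)$ has scale $j$. Then $X$ is not alive, or $u\in Z_t(X)\setminus X_t$, or $u\in X_t\setminus O_t(X)\subseteq W_t(X)$. Scales strictly increase along links by Lemma 3.1(3), so $X$ is determined by $u$ and $j$. Therefore
$$\|\mathrm{lost}\|\le\|\mathrm{bad}\|+2\|\mathrm{off}\|+\|\mathrm{idle}\|+\|\mathrm{wrong}\|\lesssim p^3\cdot\mathrm{OPT}.$$

For $u\ne v$, let $x(u,v)=\mathrm{time}[u\text{ is unplaced and }U(u,v)\le t]$. Define $x^*(u,v)$ in the same way from $U^*$. At every time between $U(u,v)$ and $U^*(u,v)$, one of $u,v$ is unplaced. Hence
$$|U(u,v)-U^*(u,v)|\le x(u,v)+x^*(u,v)+x(v,u)+x^*(v,u).$$

Order $V$ by $U(u,\cdot)$, starting with $u$, and let $v$ be the $i$-th vertex. Whenever $u$ is unplaced and $U(u,v)\le t$, its level is at least $i/2$. So $x(u,v)\le\mathrm{lost}^\uparrow(u,j)$, where $j$ is the least scale that is at least $i/2$, and $x(u,v)=0$ if there is no such scale. Each scale $j$ arises from at most $2j$ values of $i$. Thus $\sum_{u,v}x(u,v)^p\le2\|\mathrm{lost}^\uparrow\|^p$, and the same holds for $x^*$.

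Fact 2.1 now gives $\|U-U^*\|_p\lesssim p^4\cdot\mathrm{OPT}$, and the triangle inequality finishes the proof. ∎

### 3.2 MPC Implementation

Sorting, prefix sums and batched searching take $O(1)$ rounds with linear total memory [GSZ11]. We need nothing else.

**Computing atoms.** Sorting the listed entries of each row gives all values $r_j(u)$. Every edge of $H_j$ is a listed pair or a loop. We treat all scales in parallel.

With high probability, each vertex has $O(\log n)$ neighboring centers in each $H_j$. For every edge $uw$ and every center $c$ adjacent to $w$, emit the record $(u,c)$. Counting records gives all nonzero values $|\Gamma_j(u)\cap\Gamma_j(c)|$. These determine the dense centers, the kept centers and the atoms. The life of an atom is given by two order statistics of its members' values $r_j$ and $r_{j^+}$.

**Computing trust.** Each vertex lies in $O(\log n)$ atoms. For each ordered pair $X,Y$ of them, it emits $(X,Y,r_{j_Y}(u))$. Sorting these records gives the interval during which $X$ points to $Y$.

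Atoms of one scale are disjoint, so $X$ ever points to at most one atom per scale. Send these $O(\log n)$ intervals to all members of $X$. A vertex now holds $O(\log^2n)$ words and finds $R(u)$ locally. Exhaustive search takes polynomial time, and evaluating the objective within a factor $2$ suffices.

**Computing links.** For each $u$, the charged times form polylogarithmically many intervals, each tagged with an atom. Sorting their endpoints and taking prefix sums gives the safe intervals of every atom.

The supporters of $Y$ only grow during its life. So the time from which $j_X/2$ members of $X$ support $Y$ is again an order statistic. Each link is then the earliest answer to a batch of queries of the form "find the first safe time of $Y$ that is at least $s$".

To obtain an ordinary dendrogram, sort the links entering each atom by time and join them in a path.

All steps use $(m+n)\,\mathrm{polylog}\,n$ words. Together with Theorem 3.9, this proves Theorem 1. ∎

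### 3.3 Hierarchical Correlation Clustering and Tree Metrics

We prove Theorem 2 by checking that the known reductions [ABF+99, AC11, CDK+24] fit in $O(1)$ rounds. Let $\alpha$ be the ratio in Theorem 1.

**Hierarchical correlation clustering.** Put $\tau_h=\sum_{i<h}w_i$ and $M=\tau_{\ell+1}$. A hierarchy corresponds to an ultrametric with values among the $\tau_h$: a pair first joined in layer $h$ gets distance $\tau_h$.

Let $c_{uv}(\tau)$ be the cost of the pair $uv$ when its distance is $\tau$. Every layer between $\tau$ and $\tau'$ is violated by exactly one of these two choices. Therefore
$$|c_{uv}(\tau)-c_{uv}(\tau')|\le|\tau-\tau'|\le c_{uv}(\tau)+c_{uv}(\tau').$$

Let $D(u,v)$ minimize $c_{uv}$. It is computed by prefix sums over the layers containing $uv$, and we take $D(u,v)=M$ if there are none. Let $\mathrm{opt}$ be the optimal cost and $c_0=\sum_{uv}c_{uv}(D(u,v))\le\mathrm{opt}$.

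Some ultrametric is within $\ell_1$ distance $c_0+\mathrm{opt}$ of $D$. All our link times are values of $D$ or equal $M$, so the output is a hierarchy. Its cost is at most $c_0+\alpha(c_0+\mathrm{opt})\le(1+2\alpha)\,\mathrm{opt}$.

**Tree metrics.** Let $T^*$ be an optimal tree metric, and put $e=|D-T^*|$ and $M=\max D$. Choose a uniformly random vertex $a$ and set $h(u)=D(a,u)$. Let $g(u,v)$ be $\frac12(h(u)+h(v)-D(u,v))$, clamped to the interval $[0,\min\{h(u),h(v)\}]$.

Root $T^*$ at $a$, and let $g^*(u,v)$ be the depth of the lowest common ancestor of $u$ and $v$. It satisfies the same formula and bounds with $T^*$ in place of $D$. Hence
$$|g(u,v)-g^*(u,v)|\lesssim e(u,v)+e(a,u)+e(a,v).$$
Since $\mathbb E_a\sum_{u,v}e(a,u)^p=2\|e\|_p^p$, the right side has $\ell_p$ norm $\lesssim\|e\|_p$ with probability $0.99$.

Off the diagonal, $\max\{0,M-g^*\}$ is an ultrametric. Applying Theorem 1 to $D'=M-g$ therefore gives $U$ with $\|U-D'\|_p\lesssim\alpha\|e\|_p$.

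Draw the dendrogram of $U$ with time $t$ at depth $M-t$. A vertex $u$ links no earlier than $\min_{v\neq u}D'(u,v)\ge M-h(u)$. So we can set the length of its leaf edge to put $u$ at depth $h(u)$. The resulting tree metric is
$$T(u,v)=h(u)+h(v)-2\big(M-U(u,v)\big).$$
Comparing with $T^*(u,v)=T^*(a,u)+T^*(a,v)-2g^*(u,v)$ gives $\|T-D\|_p\lesssim\alpha\|e\|_p$. ∎

## 4 Explicit Output

**Upper bound.** Scales increase along links, so each vertex reaches the root in $O(\log n)$ links. By pointer doubling, each vertex learns its whole path in $O(\log\log n)$ rounds. Two such paths determine $U(u,v)$.

Times also increase along links. For hierarchical correlation clustering with a constant number of layers, $O(1)$ rounds therefore suffice, as in [CLM+21].

**Lower bound.** As in [GKU19], we use a fast algorithm to take long steps around a cycle. Suppose an algorithm outputs all distances of an $\alpha$-approximate $\ell_1$ fit in $r$ rounds, with probability $0.9$, where $\alpha$ is polylogarithmic.

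We first use it to compose $k=\lceil\sqrt{\log N}\rceil$ permutations of $[N]$. The permutations define $N$ disjoint paths through layers $0,\dots,k$. Take a polylogarithmic integer $K\ge40\alpha k$, and replace each node of layer $i$ by a block of $K^i$ points. This gives $N^{1+o(1)}$ points in total.

Put $\sigma_i=K^{-2i}$. Two points on the same path, in equal or consecutive layers the higher of which is $i$, get distance $1-\sigma_i$. All other pairs get distance $1$. This matrix can be built in $O(1)$ rounds.

Consider the ultrametric that gives distance $1-\sigma_i$ to all pairs on one path whose higher layer is $i$, and distance $1$ across paths. Its error per path is at most
$$\sum_{i=2}^kK^i\cdot2K^{i-2}\cdot\sigma_i\le2k/K^2 .$$
So the algorithm's output $U$ has error $\mathcal E\le2\alpha kN/K^2$ with probability $0.9$.

Pick a uniformly random representative from each block, and let $t=1-\sigma_k/2$. Call a path *spoiled* if either

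- two of its consecutive representatives have $U>t$, or
- its last representative has $U\le t$ to the last representative of another path.

Between blocks $i-1$ and $i$ of a path there are $K^{2i-1}$ pairs, and each pair with $U>t$ has error at least $\sigma_i/2$. So the first event, for these two blocks, has probability at most $2K$ times the error on those pairs. Similarly, the second event, for two given last blocks, has probability at most twice the error on their pairs, and it spoils two paths. The expected number of spoiled paths is therefore at most $2K\mathcal E\le N/10$.

On an unspoiled path, the ultrametric inequality shows that the first point is within $t$ of exactly one last-layer representative, namely its own. This reveals where the path ends.

Now rename every layer by an independent uniformly random permutation before building the instance. Each fixed starting point then receives the right answer with probability at least $0.81$. Taking the majority of $O(\log N)$ parallel repetitions, we compose $k$ permutations in $r+O(1)$ rounds with high probability.

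Finally, given one $n$-cycle or two $n/2$-cycles, let $\pi$ map each oriented edge to the next one along its cycle. The power $\pi^{n/2}$ is the identity exactly when there are two cycles. Horner's rule in base $k$ computes it with $O(\log n/\log k)$ compositions of at most $k$ permutations. This takes
$$O\!\left((r+1)\,\frac{\log n}{\log\log n}\right)$$
rounds, with local memory $n^{\delta+o(1)}$ and polynomial total memory. If $r=o(\log\log n)$, the conjecture fails. This proves Theorem 3. ∎

## 5 Conclusions and Future Work

A near-optimal hierarchy can be computed in a constant number of sublinear-memory rounds, as a single clustering can. Under the 1-vs-2 cycle conjecture, reading off its distances takes $\Theta(\log\log n)$ rounds.

Several questions remain. Our ratio is a large constant, and one would like it to approach the ratios known for one layer. Our success probability is a constant, whereas [CLM+21] achieve $1-1/n$. We also do not know whether the dependence on $p$ can be removed in constantly many rounds.
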